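# A C^∞ connecting lemma for area-preserving surface maps and the density of homoclinic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le r\le\infty$. We prove that for a $C^r$-generic area-preserving diffeomorphism of a closed oriented surface, every hyperbolic periodic point $p$ satisfies
$$\overline{W^s(p)\pitchfork W^u(p)}=\overline{W^s(p)}=\overline{W^u(p)}.$$
This answers a question of Franks and Le Calvez that goes back to Poincaré. The proof rests on a $C^\infty$ connecting lemma for nonnegative Hamiltonian perturbations. It also gives a proof of the smooth closing lemma on surfaces without holomorphic curves or gauge theory, and extends that lemma to irrational Hamiltonian isotopy classes under a sharp condition. We also prove the density of homoclinic orbits for generic Reeb flows in dimension three.

## 1. Introduction

Let $f$ be a diffeomorphism of a surface $S$ preserving an area form $\omega$. A *saddle* is a hyperbolic periodic point $p$. Its *branches* are the two halves of $W^s(p)\setminus\{p\}$ and the two halves of $W^u(p)\setminus\{p\}$. A *homoclinic point* of $p$ is a point of $W^s(p)\cap W^u(p)\setminus\{p\}$, and a *homoclinic orbit* of $p$ is the orbit of such a point. We write $h(p)$ for the closure of the set of transverse homoclinic points of $p$.

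For generic $f$ on a closed surface, the four branches of $p$ have the same closure $K(p)$. Franks and Le Calvez [FL] built their topological description of generic area-preserving dynamics around these sets. They called the study of the dynamics on $K(p)$ crucial, and raised the question whether the homoclinic points of $p$ are generically dense in $K(p)$. They observed that a positive answer would imply the generic density of periodic points; see also [F]. We show that the answer is yes.

### Previous results

* In the $C^1$ topology, generic density of homoclinic points is due to Takens [T], and to Xia [X1] in higher dimensions. Much more follows from the connecting lemmas of Hayashi [H] and Bonatti–Crovisier [BC]. These perturbation methods are specific to $C^1$.
* For all $r$, the generic *existence* of a homoclinic point for each saddle is known. It was proved by Robinson [R2] and Pixton [P] on the sphere, by Oliveira [O] on the torus, and by Le Calvez and Sambarino [LS] in general. Colin, Hryniewicz and Rechtman [CHR] proved it for Reeb flows in dimension three.
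* Generically, the branches of a saddle have equal closures [M, KLN], and the union of all stable manifolds is dense [FL, X2, KLN].
* The $C^\infty$ closing lemma was proved by Irie [I] for Reeb flows in dimension three and by Asaoka and Irie [AI] for Hamiltonian surface maps. Cristofaro-Gardiner–Prasad–Zhang [CPZ] and Edtmair–Hutchings [EH] (with [CPPZ]) extended it to area-preserving maps. These proofs use embedded contact homology or periodic Floer homology. For maps, they work within Hamiltonian isotopy classes that satisfy a rationality condition.

The closing lemma does not answer the question about $K(p)$. This set may be nowhere dense, and the periodic orbits produced by the closing lemma may all lie in islands outside it.

### New results

The main perturbation result has no genericity hypothesis.

**Theorem A (connecting lemma).** *Let $(S,\omega)$ be a surface without boundary and of finite area, and let $f$ be a $C^\infty$ diffeomorphism preserving $\omega$. Let $\Gamma$ be a branch of a saddle $p$ that contains a transverse homoclinic point of $p$. Let $(\theta_t)_{0\le t\le1}$ be the isotopy generated by a smooth Hamiltonian $H_t\ge0$, supported in a compact set $Z$ disjoint from the orbit of $p$. Assume that $H_0$ does not vanish identically on $\Gamma$.*

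*Then for every $\tau\in(0,1]$ there is $t\in[0,\tau]$ such that $f\circ\theta_t$ has a homoclinic orbit of $p$ that meets $Z$.*

Now let $S$ be closed and connected, of genus $g$, and put $N_g=\max(0,2g-2)$. A *Hamiltonian isotopy class* is a coset $f\cdot\mathrm{Ham}(S,\omega)$ in $\mathrm{Diff}^\infty_\omega(S)$, with the $C^\infty$ topology.

**Theorem B.** *Let $\mathcal X$ be either $\mathrm{Diff}^r_\omega(S)$, with $1\le r\le\infty$, or any Hamiltonian isotopy class. There is a residual set $\mathcal R\subset\mathcal X$ such that every $f\in\mathcal R$ with more than $N_g$ periodic points has the following properties.*

*(a) For every saddle $p$ we have $h(p)=\overline{W^s(p)}=\overline{W^u(p)}$.*

*(b) Saddles and transverse homoclinic points are dense in $S$.*

*If $\mathcal X$ is $\mathrm{Diff}^r_\omega(S)$ or $\mathrm{Ham}(S,\omega)$, then $\mathcal R$ can be chosen so that (a) and (b) hold for all $f\in\mathcal R$.*

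**Corollary C.** *For generic $f\in\mathrm{Diff}^r_\omega(S)$ and every saddle $p$, of period $q$ say, the map $f^q|_{K(p)}$ is topologically mixing and has dense periodic points.*

In particular, this applies to the continuum that joins the two frontier components of a region of instability in [FL, Theorem 8.6].

**Corollary D.** *Let $f\in\mathrm{Diff}^r_\omega(S)$ be arbitrary, and let $p$ be a saddle. Let $z_1,\dots,z_k$ be distinct points of $\overline{W^s(p)}\cup\overline{W^u(p)}$. After an arbitrarily $C^r$-small area-preserving perturbation, these points lie, in the given order, on a single transverse homoclinic orbit of the continuation of $p$.*

For $\mathrm{Diff}^r_\omega(S)$ and for rational classes, generic density of periodic points is known by the works above. For irrational classes it can fail, by Herman's example on the torus. Edtmair and Hutchings [EH, §1] ask in which classes it holds.

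**Corollary E.** *Periodic points are generically dense in a Hamiltonian isotopy class if and only if the class contains no nonempty open set of maps with at most $N_g$ periodic points. In particular, for $g\ge2$ they are generically dense in every class, rational or not, whose mapping class has infinite order.*

**Theorem F.** *Let $\xi$ be a co-oriented contact structure on a closed $3$-manifold. For a $C^\infty$-generic contact form defining $\xi$ and every hyperbolic closed Reeb orbit $\gamma$, the transverse homoclinic orbits of $\gamma$ are dense in $\overline{W^s(\gamma)}=\overline{W^u(\gamma)}$.*

As in the question of [FL], density always refers to the topology of the ambient manifold. We do not prove density for the finer topology of $W^u(p)$ as an immersed line.

### The idea

Suppose that no homoclinic orbit ever meets $Z$. Then some arc $I\subset W^u(p)$ is disjoint from $W^s(p)$. By Poincaré recurrence, long pieces of $W^s(p)$ cut off regions of arbitrarily small area next to $I$.

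Under the perturbation, the corners of such a region stay fixed, because they are homoclinic points. Its stable sides move by a Hamiltonian of constant sign, which is bounded away from zero near the middle of $I$. This transports a definite amount of area from one part of the region to another. A graph selector shows that this is impossible in a region of small area, however complicated its shape.

The use of nonnegative perturbations comes from [I, AI]. The relation between homoclinic actions and areas is classical [MMP]. So is the monotonicity of minimax values under positive isotopies [V, CFP].

**Conventions.** Hamiltonian vector fields are defined by $\iota_X\omega=dH$, and isotopies start at the identity. If $H_t,H'_t$ generate $\theta_t,\theta'_t$ and $k$ preserves $\omega$, then
$$H_t+H'_t\circ\theta_t^{-1},\quad -H_t\circ\theta_t,\quad H_t\circ k\qquad\text{generate}\qquad\theta_t\theta_t',\quad\theta_t^{-1},\quad k^{-1}\theta_tk. \tag{1}$$
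We freely use the $\lambda$-lemma and the Birkhoff–Smale theorem.

## 2. An area estimate

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\mathbb A=\mathbb T\times\mathbb R$, with area form $dx\wedge dy$. The next lemma is the graph selector of Chaperon and Sikorav [C]. We recall its derivation.

**Lemma 2.1.** *Let $L\subset\mathbb A$ be a smooth essential simple closed curve, oriented like $\mathbb T\times\{0\}$, and let $a=\int_Ly\,dx$. Let $(\psi_t)_{0\le t\le\tau}$ be generated by a compactly supported Hamiltonian $G_t$. There is a Lipschitz function $u:[0,\tau]\times\mathbb R\to\mathbb R$ such that $u(t,x+1)=u(t,x)+a$ and, almost everywhere,*
$$(x,\partial_xu)\in\psi_t(L),\qquad \partial_tu=-G_t(x,\partial_xu). \tag{2}$$

*Proof.* Conjugating by a vertical translation, and adding $ax$ to $u$ at the end, reduces to $a=0$. Then $L$ is Hamiltonian isotopic to the zero section. Indeed, a smooth isotopy between the two curves can be corrected by vertical translations to keep $\int y\,dx=0$, and it then extends to a Hamiltonian isotopy.

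We use two standard facts about generating functions [S, V, Th].

First, there is a smooth family $\Phi(t,x,\zeta)=Q(\zeta)+b(t,x,\zeta)$, with $x\in\mathbb T$ and $\zeta\in\mathbb R^d$, that generates $\psi_t(L)$. Here $Q$ is a nondegenerate quadratic form and $b$ has bounded first derivatives. "Generates" means that $0$ is a regular value of $\partial_\zeta\Phi(t,\cdot,\cdot)$, and that $(x,\zeta)\mapsto(x,\partial_x\Phi)$ maps its zero set diffeomorphically onto $\psi_t(L)$.

Second, each function $\Phi(t,x,\cdot)$ has a minimax critical value $u(t,x)$, and the minimax is $1$-Lipschitz for the uniform norm. Hence $u$ is Lipschitz.

On the compact surface $\Sigma=\{(t,x,\zeta):\partial_\zeta\Phi=0\}$ we have $d\Phi=y\,dx+\partial_t\Phi\,dt$, where $y=\partial_x\Phi$. Parametrize $\Sigma$ by $(t,s)$ so that $(x,y)=\psi_t(\ell(s))$, where $\ell$ parametrizes $L$. Evaluating $dd\Phi=0$ on $(\partial_s,\partial_t)$ and using Hamilton's equations gives
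$$\partial_s\big(\partial_t\Phi+G_t(x,y)\big)=0.$$
After adding a function of $t$ to $\Phi$, we therefore have $\partial_t\Phi=-G_t(x,y)$ on $\Sigma$.

By Sard's theorem, almost every $(t,x)$ is a regular value of the projection $\Sigma\to[0,\tau]\times\mathbb T$. Near such a point, $\Sigma$ consists of finitely many graphs $\zeta=\zeta_i(t,x)$. Each smooth function $u_i=\Phi(t,x,\zeta_i(t,x))$ satisfies (2), and at every point $u$ equals one of the $u_i$. Since $du=du_i$ almost everywhere on $\{u=u_i\}$, the lemma follows. ∎

**Proposition 2.2.** *Let $X\subset\{y\ge0\}$ be a compact connected set separating the two ends of $\mathbb A$. Let $\Omega$ be the component of $\mathbb A\setminus X$ containing $\{y<0\}$, and put $\varepsilon=\operatorname{area}(\Omega\cap\{y>0\})$.*

*Let $(\psi_t)_{0\le t\le\tau}$ be generated by $G_t\le0$, supported in a compact subset of $(0,1)\times(0,\infty)\subset\mathbb A$. Suppose there are a compact interval $J\subset(0,1)$ and constants $c,\delta>0$ such that*
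$$G_t<-c\quad\text{on }\psi_t(X)\cap(J\times[0,\delta]),\qquad 0\le t\le\tau.$$
*Then $\varepsilon\ge\frac12\min(c\tau,\ \delta|J|)$.*

*Proof.* Fix $\eta>0$ and put $\varepsilon'=\varepsilon+\eta$. Compactify $\mathbb A$ to a sphere. Since $X$ is connected, the union of $\Omega$ and the lower end is simply connected. Images of circles under a Riemann map give smooth essential simple closed curves $L$, in arbitrarily small neighbourhoods of $X$, such that the region below $L$ lies in $\Omega$.

The isotopy is the identity on $\{y\le0\}$, so $\psi_t(X)\subset\{y\ge0\}$. By compactness we can choose $L$ so that, for all $t$,
$$\psi_t(L)\subset\{y>-\eta\},\qquad G_t<-c\ \text{ on }\ \psi_t(L)\cap\big(J\times(-\infty,\delta]\big). \tag{3}$$
The area between $\{y=-\eta\}$ and $L$ is $a+\eta$, where $a=\int_Ly\,dx$. Thus $a+\eta\le\varepsilon'$.

Let $u$ be given by Lemma 2.1. As $G_t$ vanishes for $x$ near $0$, the value $u(t,0)$ is independent of $t$. Normalize it to be $0$, and put $w=u+\eta x$. By (2) and (3), $w$ is nondecreasing in $x$. Hence
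$$0\le w(t,x)\le w(t,1)=a+\eta\le\varepsilon'\qquad(0\le x\le1).$$
It follows that for each $t$ the set $\{x\in J:\partial_xu>\delta\}$ has measure at most $\varepsilon'/\delta$.

By (2) and (3), we have $\partial_tw\ge0$ almost everywhere, and $\partial_tw>c$ at almost every $(t,x)$ with $x\in J$ and $\partial_xu\le\delta$. Therefore
$$\varepsilon'|J|\ \ge\ \int_J\big(w(\tau,x)-w(0,x)\big)\,dx\ \ge\ c\tau\Big(|J|-\frac{\varepsilon'}{\delta}\Big).$$
So either $\varepsilon'\ge\delta|J|/2$ or $\varepsilon'\ge c\tau/2$. Let $\eta\to0$. ∎

## 3. Regions of small area

In this section $S$ and $f$ are as in Theorem A, and $p$ is a fixed saddle with invariant branches. Let $\Gamma$ be an unstable branch containing a transverse homoclinic point, and fix $z_0\in\Gamma$.

### Rectangles

Two iterates of the homoclinic point bound an arc of $\Gamma$ with $z_0$ in its interior. Around a slightly longer arc choose a chart $N=(0,1)\times(-y_0,y_0)$, with $p\notin N$, such that:

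* the axis $(0,1)\times\{0\}$ lies in a compact arc of $\Gamma$;
* $z_0=(x_0,0)$, and for some $x_1<x_0<x_2$ the segments $\{x_i\}\times(-y_0,y_0)$, $i=1,2$, lie in a compact arc of $W^s(p)$;
* $\omega=\pm dx\wedge dy$.

The first two conditions can be met by transversality. For the third, write $\omega=\rho\,dx\wedge dy$, replace $y$ by $\int_0^y|\rho|\,dy$, and shrink the chart.

Let $\alpha\subset\Gamma$ be a short arc around a transverse homoclinic point. By the $\lambda$-lemma, for large $m$ the arc $f^m(\alpha)$ contains the graph of a function $r_m$ on $[x_1,x_2]$, with $r_m\to0$. For large $m$ this graph misses the axis, since $f^m(\alpha)$ leaves every compact arc of $\Gamma$. After passing to a subsequence and reflecting the coordinates if necessary, we have $r_m>0$ and $\omega=dx\wedge dy$.

We call the sets
$$R=\{x_1\le x\le x_2,\ 0\le y\le r_m(x)\}$$
*rectangles*. They all have the same bottom side, and they can be arbitrarily thin. Write $\partial^uR\subset\Gamma$ for the union of the top and bottom sides, and $\partial^sR\subset W^s(p)$ for the union of the vertical sides.

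### Cutting by the stable manifold

Suppose that $I\subset(x_1,x_2)\times\{0\}$ is a compact arc with $z_0$ in its interior $I^\circ$, and that
$$I\cap W^s(p)=\emptyset.$$
Let $B_0$ be a compact local stable manifold of $p$ with $f(B_0)\subset B_0$, and put $B_n=f^{-n}(B_0)$. For $n$ so large that $\partial^sR\subset B_n$, let $P_n(R)$ be the component of $\operatorname{int}R\setminus B_n$ containing the points just above $I$. It is well defined because $B_n$ is compact and misses $I$. The sets $P_n(R)$ decrease with $n$.

**Lemma 3.1.** *There is a rectangle $R$ such that $\operatorname{area}P_n(R)\to0$.*

*Proof.* Take any rectangle $R$ and put $P=\bigcap_nP_n(R)$. If $P$ has zero area, we are done. Suppose it has positive area.

Since $p\notin R$, for all large $k$ we have $f^{-k}(\partial^uR)\cap R=\emptyset$, that is,
$$f^k(R)\cap\partial^uR=\emptyset. \tag{4}$$
By Poincaré recurrence there is such a $k$ with $f^k(P)\cap P\ne\emptyset$. The connected set $f^k(P_{n+k}(R))$ misses $\partial^uR$ by (4). It also misses $f^k(B_{n+k})=B_n\supset\partial^sR$, and it meets $P_n(R)$. Hence it lies in $P_n(R)$.

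Thus $f^k(P)\subset P$. These two sets have the same area, so almost every point of $P$ lies in $f^k(R)$.

By (4), the compact set $f^k(R)$ misses the bottom of $R$. Choose a thinner rectangle $R'\subset R$ disjoint from $f^k(R)$. Then $\bigcap_nP_n(R')\subset P\cap R'$ has zero area, so $R'$ has the required property. ∎

## 4. Proof of Theorem A

Write $f_t=f\circ\theta_t$.

**Step 0: reductions.** We may assume that $\Gamma$ is unstable. Indeed, $\theta_t$ preserves $Z$ and conjugates $f_t^{-1}$ to $f^{-1}\theta_t^{-1}$. For the form $-\omega$, the isotopy $\theta_t^{-1}$ is generated by $H_t\circ\theta_t\ge0$.

We may also assume that $f$ fixes $p$ and its branches. Indeed, let $f^q$ do so. Then $f_t^q=f^q\circ\Theta_t$, where
$$\Theta_t=(f^{-(q-1)}\theta_tf^{q-1})\circ\dots\circ(f^{-1}\theta_tf)\circ\theta_t.$$
By (1), $\Theta_t$ is generated by a nonnegative Hamiltonian that is at least $H_0$ at time $0$. It is supported in $Z'=\bigcup_{0\le i<q}f^{-i}(Z)$, which misses $p$. If $z\in Z'$ and $i\ge0$ is minimal with $f^i(z)\in Z$, then $f_t^i(z)=f^i(z)\in Z$. So the conclusion for $(f^q,\Theta_t,Z')$ implies the conclusion for $(f,\theta_t,Z)$.

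Assume, for a contradiction, that

> $(*)$ for every $t\in[0,\tau]$, no homoclinic orbit of $p$ for $f_t$ meets $Z$.

We are free to decrease $\tau$.

**Step 1: choosing the rectangle.** Choose $z_0\in\Gamma$ with $H_0(z_0)>0$, a chart $N$ as in Section 3, and a short arc $I$ of the axis around $z_0$ with $I\subset Z$. By $(*)$ at $t=0$, the arc $I$ misses $W^s(p)$. Fix a rectangle $R$ given by Lemma 3.1, and write $P_n=P_n(R)$.

Let $A\subset\Gamma\cup\{p\}$ be a compact arc starting at $p$ and containing both the axis of $N$ and the top of $R$. Then $f^{-1}(A)\subset A$. Choose $j\ge0$ with $f^{-j}(A)\cap Z=\emptyset$.

Replace $\theta_t$, $H_t$ and $Z$ by $f^j\theta_tf^{-j}$, $H_t\circ f^{-j}$ and $f^j(Z)$. This conjugates $f_t$ by $f^j$, so $(*)$ still holds. We keep $z_0,N,I,R,A$ unchanged. Now
$$A\cap Z=\emptyset,\qquad H_0(f^j(z_0))>0. \tag{5}$$
By shifting the indices of the $B_n$ and $P_n$, we may also assume $B_0\cap Z=\emptyset$. Then $f_t=f$ on $B_0$ and $f_t^{-1}=f^{-1}$ on $A$. Hence, for all $t$,
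$$B_0\subset W^s(p,f_t),\qquad A\subset W^u(p,f_t). \tag{6}$$

**Step 2: the motion of the stable manifold.** Put $\psi^n_t=f_t^{-n}\circ f^n$. By (6),
$$\psi_t^n(B_n)=f_t^{-n}(B_0)\subset W^s(p,f_t). \tag{7}$$
We have $\psi^{n+1}_t=\psi_t^n\circ(f^{-n}\theta_t^{-1}f^n)$. By (1) and induction, $\psi^n_t$ is generated by
$$G^n_t=-\sum_{i=0}^{n-1}H_t\circ\theta_t\circ f_t^i\ \le\ 0. \tag{8}$$

We now fix constants that do not depend on $n$. By (5), the term $i=j$ of the sum is positive at $(t,z)=(0,z_0)$. After decreasing $\tau$, we find $c>0$ and a box $V=J\times[0,\delta]$ with the following properties. The compact interval $J$ is a neighbourhood of $x_0$ with $J\times\{0\}\subset I^\circ$, the box lies strictly below the top of $R$, and
$$G_t^n<-c\ \text{ on }V\qquad\text{for all }n>j\text{ and }t\in[0,\tau]. \tag{9}$$

Fix $n_0>j$ with $\partial^sR\subset B_{n_0}$. For $n\ge n_0$ we have $\psi_t^n=\psi_t^{n_0}$ on $B_{n_0}$, because $f_t=f$ on $B_0$. The two lower corners of $R$ are homoclinic points of $f$, so their orbits miss $Z$. Hence $\psi_t^{n_0}$ is the identity on a neighbourhood of these corners that is independent of $t$. The remainder of $\partial^sR$ lies in a compact subset of $N\cap\{y>0\}$. Decreasing $\tau$ one last time, we obtain
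$$\psi^n_t(\partial^sR)\subset N^+:=N\cap\{y\ge0\}\qquad\text{for all }n\ge n_0\text{ and }t\in[0,\tau]. \tag{10}$$

We will show that
$$\operatorname{area}P_n\ge\tfrac12\min(c\tau,\delta|J|)\qquad\text{for all }n\ge n_0. \tag{11}$$
This contradicts the choice of $R$. From now on $n\geq n_0$ is fixed. The cutoff functions below depend on $n$, but the bound (11) does not involve them.

**Step 3: making the unstable sides stationary.** Consider the compact sets
$$E=\{(t,z):0\le t\le\tau,\ z\in\psi^n_t(B_n)\},$$
$$E'=\{(t,z)\in E: f_t^i(z)\in Z\text{ for some }0\le i<n\}.$$
If $(t,z)\in E'$, then $z\notin A$. Otherwise, by (6) and (7), $z$ would be a homoclinic point of $f_t$ whose orbit meets $Z$, contrary to $(*)$.

Choose a smooth function $\chi:S\to[0,1]$ equal to $0$ near $A$ and to $1$ near the projection of $E'$ to $S$. By (8), $G^n$ vanishes near each point of $E\setminus E'$. Therefore
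$$\chi G^n=G^n\quad\text{on a neighbourhood of }E. \tag{12}$$
Let $\tilde\psi_t$ be generated by $\chi G^n_t$. It is the identity near $A$. By (12) and uniqueness for ordinary differential equations, it agrees with $\psi^n_t$ on $B_n$.

Together with (10), this gives $\tilde\psi_t(\partial R)\subset N^+$. It follows that $\tilde\psi_t(R)\subset N^+$. Indeed, for $w\notin N^+$ the path $t\mapsto\tilde\psi_t^{-1}(w)$ starts outside $R$ and never meets $\partial R$.

**Step 4: applying the area estimate.** Regard $N$ as a subset of $\mathbb A$. Choose a smooth compactly supported function $\chi':N\to[0,1]$ equal to $1$ near the compact set $\bigcup_{t\le\tau}\tilde\psi_t(R)$. Define
$$\hat G_t=\chi'\chi G^n_t\ \text{ on }N^+,\qquad \hat G_t=0\ \text{ on }\mathbb A\setminus N^+.$$
Since $\chi$ vanishes near the axis, $\hat G_t$ is smooth and supported in a compact subset of $(0,1)\times(0,\infty)$. It is nonpositive, and its isotopy $\hat\psi_t$ agrees with $\tilde\psi_t$ on $R$.

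Put
$$X=\big((\mathbb T\times\{0\})\setminus I^\circ\big)\ \cup\ (\text{top of }R)\ \cup\ (B_n\cap R).$$
This compact set contains $\partial R\setminus I^\circ$ and separates the ends of $\mathbb A$.

It is also connected. To see this, start at a point of $B_n\cap R$ and follow $B_n$ towards $p\notin R$. One stays in $R$ until one reaches $\partial R$, and the point reached is not in $I$.

The component of $\mathbb A\setminus X$ containing $\{y<0\}$ is
$$\Omega=\{y<0\}\cup I^\circ\cup P_n.$$
Indeed, this set is open, connected and disjoint from $X$, and its frontier lies in $X$.

Finally, let $z\in\hat\psi_t(X)\cap V$. The first two pieces of $X$ are fixed by $\hat\psi_t$ and miss $V$. Hence $z\in\psi_t^n(B_n\cap R)\subset\tilde\psi_t(R)$. By (12) and (9),
$$\hat G_t(z)=G^n_t(z)<-c.$$
Proposition 2.2 now gives (11). This contradiction proves Theorem A. ∎

**Corollary 4.1.** *Let $f,p,\Gamma$ be as in Theorem A, and let $D$ be an open set meeting $\Gamma$. There are arbitrarily $C^\infty$-small time-dependent Hamiltonians, compactly supported in $D$ away from the orbit of $p$, whose time-one map $\theta$ has the following property: $f\circ\theta$ has a transverse homoclinic orbit of $p$ meeting $D$.*

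*Proof.* Apply Theorem A to a bump function in $D$. For some arbitrarily small $t$, the map $f_t$ has a homoclinic orbit through a point $z\in D$. The point $z$ is isolated in the closure of its orbit. If the intersection is tangential, precompose $f_t$ with a small Hamiltonian rotation about $z$, supported in a disc that misses the rest of this closure. This preserves the orbit and the unstable tangent line at $z$, and turns the stable tangent line. ∎

## 5. Density of homoclinic points

Let $S$ and $\mathcal X$ be as in Theorem B. Then $\mathcal X$ is a second countable Baire space. Its $C^\infty$ elements are dense [Z2].

### Known generic properties

Let $\mathcal G\subset\mathcal X$ be the set of maps with the following properties.

* **(G1)** Every periodic point is hyperbolic, or elliptic with eigenvalues that are not roots of unity.
* **(G2)** All intersections between stable and unstable manifolds of saddles are transverse.
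* **(G3)** Every elliptic periodic point lies in arbitrarily small closed discs, each bounded by finitely many arcs of the stable and unstable manifolds of some saddle.

The set $\mathcal G$ is residual by Robinson [R1] and Zehnder [Z1]; see [LS, §1.1]. The perturbations that achieve these properties are supported in small discs. They are therefore Hamiltonian, and $\mathcal G$ is residual in each Hamiltonian isotopy class as well.

We use the following theorems about $f\in\mathcal G$.

* **(K1)** The four branches of a saddle have the same closure ([M, KLN]; see [LS, Theorem 2.4]).
* **(K2)** If $f$ has more than $N_g$ periodic points, then every saddle has a transverse homoclinic point [LS, §1.1].
* **(K3)** The hypothesis of (K2) holds generically in $\mathrm{Diff}^r_\omega(S)$. It also holds if $f$ is Hamiltonian, or if $g\ge2$ and no positive power of $f$ is isotopic to the identity [LS, §1.1].

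### Two further generic properties

**Lemma 5.1.** *Generic $f\in\mathcal X$ has the following properties.*

*(i) If a branch of a saddle $p$ contains a transverse homoclinic point of $p$, then it is contained in $\bigcup_ih(f^i(p))$.*

*(ii) If a compact set $C$ misses $\overline{\operatorname{Per}(f)}$, then no map of $\mathcal X$ sufficiently near $f$ has a periodic point in $C$.*

*Proof.* Fix a countable basis of $S$ that is closed under finite unions.

(i) There are countably many open sets $\mathcal U\subset\mathcal X$, each with a continuous family of saddles $(p_f)_{f\in\mathcal U}$, that together account for all saddles of all maps in $\mathcal X$. Fix such a family and a basic open set $V$. Define:

* $\mathcal A$, the set of $f\in\mathcal U$ for which $V$ meets a branch of $p_f$ containing a transverse homoclinic point;
* $\mathcal B$, the set of $f\in\mathcal U$ for which $V$ meets a transverse homoclinic orbit of $p_f$.

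Both sets are open. Corollary 4.1, applied to the smooth elements of $\mathcal A$, gives $\mathcal A\subset\overline{\mathcal B}$. So $\mathcal A\setminus\mathcal B$ is nowhere dense. Property (i) holds outside these countably many nowhere dense sets.

(ii) Let $\mathcal P_V$ be the open set of maps with a nondegenerate periodic point in the basic open set $V$. By a local perturbation, every map with a periodic point in $V$ lies in $\overline{\mathcal P_V}$. Suppose $f$ lies in none of the nowhere dense sets $\partial\mathcal P_V$. Choose $V\supset C$ disjoint from $\operatorname{Per}(f)$. Then $f\notin\overline{\mathcal P_V}$, which proves (ii). ∎

Let $\mathcal R$ be the set of $f\in\mathcal G$ satisfying Lemma 5.1. By (K3), the last sentence of Theorem B follows from the rest. To prove (a) and (b), fix $f\in\mathcal R$ with more than $N_g$ periodic points.

The next lemma is standard; compare [FL, §6].

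**Lemma 5.2.** *Every saddle $p$ has arbitrarily small closed disc neighbourhoods with boundary in $W^s(p)\cup W^u(p)$.*

*Proof.* Pass to an iterate that fixes $p$ and its branches. By (K2), some unstable branch $\Gamma$ contains a transverse homoclinic point. Take a rectangle $R$ as in Section 3; apart from the normalization of $\omega$, that construction only needs $f$ to be $C^1$. The interior of $R$ meets $\Gamma$, namely along the top of a thinner rectangle.

By (K1), the other unstable branch also meets $\operatorname{int}R$. It starts outside $R$ and misses $\partial^uR$, so it meets $\partial^sR$. Apply the same argument to $f^{-1}$. With (G2), we conclude that all four branches contain transverse homoclinic points.

By the $\lambda$-lemma, arcs of $W^u(p)$ converge in the $C^1$ topology to $W^u_{\rm loc}(p)$ from both sides, and likewise for $W^s(p)$. Four such arcs bound the required neighbourhood. ∎

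**Proof of Theorem B(a).** Let $p$ have period $q$, and let $\Gamma$ be an unstable branch containing a transverse homoclinic point. Let $z\in\Gamma$. By Lemma 5.1(i), $z\in h(p')$ for some $p'$ in the orbit of $p$. The set $h(p')$ is closed and $f^q$-invariant, so it contains $p$.

Suppose $p'\ne p$. Take a disc around $p$ as in Lemma 5.2 that does not contain $p'$. Both $W^u(p')$ and $W^s(p')$ enter this disc, so both meet its boundary. Hence $W^u(p')$ meets $W^s(p)$, and $W^s(p')$ meets $W^u(p)$. These intersections are transverse, so the $\lambda$-lemma gives $h(p')=h(p)$.

Thus $\Gamma\subset h(p)$. By (K1),
$$\overline\Gamma\subset h(p)\subset\overline{W^u(p)}=\overline{W^s(p)}=\overline\Gamma.\qquad∎$$

**Proof of Corollary C.** We have $K(p)=h(p)$, so periodic points are dense in $K(p)$ by the Birkhoff–Smale theorem.

Let $U,U'$ be open sets meeting $h(p)$. Choose an arc $\alpha\subset W^u(p)\cap U$ and an arc $\beta\subset W^s(p)\cap U'$, each through a transverse homoclinic point. By the $\lambda$-lemma, $f^{qn}(\alpha)$ meets $\beta$ transversally for all large $n$. Such an intersection point lies in $f^{qn}(U\cap h(p))\cap U'$. ∎

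**Proof of Corollary D.** Choose generic maps $f_n\to f$, and let $p_n$ be the continuation of $p$. Compact arcs of invariant manifolds vary continuously. So Theorem B(a) gives $\operatorname{dist}(z_i,h(p_n))\to0$ for each $i$.

By Corollary C and the definition of $h(p_n)$, a transverse homoclinic orbit of $p_n$ passes in order through points $z_1^n,\dots,z_k^n$ with $z_i^n\to z_i$. Choose Hamiltonian diffeomorphisms $\kappa_n$, tending to the identity in $C^\infty$, with $\kappa_n(z^n_i)=z_i$. The maps $\kappa_nf_n\kappa_n^{-1}$ converge to $f$ and have the required property. ∎

## 6. Density of periodic points

We adapt the last argument of [FL], using only Hamiltonian perturbations. We need two more known results.

* **Koropecki [K, Theorem 1.1].** Let $\Lambda$ be an invariant continuum of an area-preserving homeomorphism of a closed orientable surface $S$. If $\Lambda\ne S$ and $\Lambda$ contains no periodic point, then $\Lambda$ is annular. That is, it has arbitrarily small open annular neighbourhoods $A$ such that $A\setminus\Lambda$ consists of two annuli $A^\pm$, one at each end of $A$.
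* **Franks (see [FL, Theorem 3.3]).** Consider an area-preserving homeomorphism of the closed annulus, isotopic to the identity, together with a lift. If the rotation number of an invariant probability measure is rational, then it is the rotation number of a periodic orbit.

**Proof of Theorem B(b).** By (a) and the Birkhoff–Smale theorem, all stable and unstable manifolds of saddles lie in the closure of the set of saddles. By (G3), elliptic points lie in this closure too. Hence saddles, transverse homoclinic points and periodic points have the same closure $Y$. By Lemma 5.2 and (G3), every periodic point has arbitrarily small disc neighbourhoods with boundary in $Y$.

Suppose $Y\ne S$, and let $W$ be a component of $S\setminus Y$. Since area is preserved, $W$ is periodic. Let $m$ be its least period.

*The closure of $W$ contains no periodic point.* Otherwise $W$ would meet arbitrarily small discs without meeting their boundaries. It would then be contained in all of them, which is impossible.

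Let $\Lambda$ be the component of $\bigcup_if^i(\overline W)$ containing $W$. It is an $f^m$-invariant continuum without periodic points. Also $\Lambda\neq S$, since $f$ has periodic points. Take an annular neighbourhood $A$ as in Koropecki's theorem, disjoint from the other components of $\bigcup_if^i(\overline W)$.

*The set $W$ is an annulus, essential in $A$.* Since $\operatorname{int}\Lambda$ misses $Y$, the set $W$ is a component of $\operatorname{int}\Lambda$. In the sphere obtained by adding the two ends to $A$, the complement of $\operatorname{int}\Lambda$ is the union of the two continua $\overline{A^+}$ and $\overline{A^-}$. So $W$ is either a disc or an annulus separating these continua. If it were a disc, Brouwer's plane translation theorem would give a fixed point of $f^m$ in $W$.

The map $f^m$ does not exchange the ends of $W$. Otherwise the Lefschetz theorem, applied on the end compactification, would give a fixed point in $W$.

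*A Hamiltonian perturbation.* Choose closed smooth annuli $C\subset W$ and $C'\subset A^+$, both essential in $A$. Choose $H\in C_c^\infty(A)$ equal to $1$ between $C$ and $C'$, and to $0$ on the other two components of $A\setminus(C\cup C')$. Its Hamiltonian flow $\phi_t$ is supported in $C\cup C'$.

The annulus $C'$ misses the orbit of $W$, and $C$ misses $f^i(W)$ for $0<i<m$. Hence
$$(f\circ\phi_t)^m|_W=f^m\circ\phi_t|_W.$$
This map extends to a homeomorphism $F_t$ of the prime end compactification of $W$, which is a closed annulus. The extension is isotopic to the identity, and its boundary maps do not depend on $t$.

It preserves the normalized area $\mu$ of $W$. This measure has full support, has no atoms, and gives no mass to the boundary. By the Oxtoby–Ulam theorem it is homeomorphic to Lebesgue measure, so Franks's theorem applies.

The rotation number of $\mu$ is additive under composition of $\mu$-preserving maps. For $\phi_t|_W$ it equals $\pm t/\operatorname{area}(W)$, since $H$ changes by $1$ across $C$. So for suitable arbitrarily small $t$, the rotation number of $\mu$ for $F_t$ is rational and differs from the two boundary rotation numbers.

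Franks's theorem then gives a periodic orbit of $F_t$ in $W$. This orbit meets $C$, because $f$ has no periodic point in $W$. This contradicts Lemma 5.1(ii). Hence $Y=S$. ∎

**Proof of Corollary E.** The condition is clearly necessary. If it holds, then maps with more than $N_g$ periodic points are dense in the class. Finitely many periodic points can be made nondegenerate by local perturbations, so these maps contain an open dense set. Theorem B(b) now gives generic density. The last assertion follows from (K3). ∎

## 7. Reeb flows

A *Birkhoff section* is a compact immersed surface whose boundary consists of closed orbits and which every orbit meets in uniformly bounded time. Its interior is embedded, disjoint from the boundary orbits, and transverse to the flow.

We use two known properties of a $C^\infty$-generic contact form defining $\xi$.

* Its Reeb flow has a Birkhoff section [CM].
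* Every branch of the stable and unstable manifolds of every hyperbolic closed orbit contains a transverse homoclinic orbit [CHR, Theorem 1.1].

Unlike the earlier ingredients, these results rely on holomorphic curves.

**Proof of Theorem F.** By the Baire argument of Lemma 5.1(i), it suffices to prove the following statement. Suppose that $\lambda$ has the two properties above, and that an open set $V$ meets $W^s(\gamma)\cup W^u(\gamma)$. Then, after an arbitrarily small perturbation among forms defining $\xi$, a transverse homoclinic orbit of the continuation of $\gamma$ meets $V$.

Let $S$ be the interior of a Birkhoff section. The form $\omega=d\lambda|_S$ is an area form of finite area, preserved by the first return map $f:S\to S$.

By the Birkhoff–Smale theorem, infinitely many hyperbolic closed orbits are homoclinically related to $\gamma$. Choose one, $\gamma'$, that is not a boundary orbit of the section. By the $\lambda$-lemma, $V$ meets $W^s(\gamma')\cup W^u(\gamma')$. Hence there are a saddle $p\in\gamma'\cap S$ of $f$, a branch $\Gamma$ of $p$, and a small open disc $D\subset S$ meeting $\Gamma$, such that some time-$T$ map of the flow sends $\overline D$ into $V$.

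Suppose $\Gamma$ is unstable; the stable case is the same. By the second generic property, $\Gamma$ meets $W^s(f^i(p))$ transversally for some $i$. By the $\lambda$-lemma and induction, it meets $W^s(f^{ki}(p))$ transversally for every $k\ge1$. In particular, it contains a transverse homoclinic point of $p$.

Corollary 4.1 gives a small Hamiltonian diffeomorphism $\theta$, supported in $D$, such that $f\circ\theta$ has a transverse homoclinic orbit of $p$ through $D$.

In a short flow box $D\times[0,\sigma]$ we have $\lambda=ds+\lambda|_D$. Reparametrize the Hamiltonian of $\theta$ to obtain a $C^\infty$-small function $G$, compactly supported in $D\times(0,\sigma)$, and put
$$\lambda'=\lambda+G\,ds.$$
This is a contact form close to $\lambda$. In the box, the kernel of $d\lambda'$ is spanned by $\partial_s+X_{G_s}$. So the return map of $\lambda'$ is $f\circ\theta$.

Thus $\lambda'$ has a transverse homoclinic orbit of $\gamma'$ through $D$. By Gray stability, a diffeomorphism $C^\infty$-close to the identity pulls $\lambda'$ back to a form defining $\xi$. If the perturbation is small enough, the resulting homoclinic orbit meets $V$, and the continuations of $\gamma$ and $\gamma'$ remain homoclinically related. By the $\lambda$-lemma, a transverse homoclinic orbit of the continuation of $\gamma$ also meets $V$. ∎
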